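\documentclass[10pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\an}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Charge class scattering for DKG in 2D]{Small data scattering in the charge class for the Dirac--Klein--Gordon system in $\R^{1+2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the Dirac--Klein--Gordon system
$$(-i\gamma^\mu\partial_\mu+M)\psi=\phi\psi,\qquad (\partial_t^2-\Delta+m^2)\phi=\overline\psi\psi\quad\text{in }\R^{1+2}$$
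with $0<m<2M$ scatter to free waves as $t\to\pm\infty$, provided the data are small in $L^2\times H^{1/2}\times H^{-1/2}$. This space is Lorentz invariant, and no weights, symmetry or additional regularity are assumed. The proof combines the null structure of $\overline\psi\psi$ and bilinear $L^2$ estimates in $U^p$ and $V^p$ spaces with the conservation of charge across null planes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preliminary}
We study the long time behaviour of solutions to the Dirac--Klein--Gordon system
\begin{equation}\label{DKG}
\left\{\begin{aligned}
(-i\gamma^\mu\partial_\mu+M)\psi&=\phi\psi,\\
(\partial_t^2-\Delta+m^2)\phi&=\overline\psi\psi\qquad\text{in }\R^{1+2},\\
(\psi,\phi,\partial_t\phi)|_{t=0}&=(\psi_0,\phi_0,\phi_1).
\end{aligned}\right.
\end{equation}
Here $\psi$ takes values in $\C^2$, $\phi$ is real, and $\overline\psi=\psi^\dagger\gamma^0$. In terms of the Pauli matrices, $\gamma^0=\sigma^3$, $\gamma^1=i\sigma^2$ and $\gamma^2=-i\sigma^1$. The charge $\norm{\psi(t)}_{L^2}^2$ is conserved, and the space
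$$\mathcal H=L^2(\R^2;\C^2)\times H^{\frac12}(\R^2;\R)\times H^{-\frac12}(\R^2;\R)$$
is called the \emph{charge class}. For free waves the natural norm of $\mathcal H$ is invariant under Lorentz boosts, while large boosts make all weaker Sobolev norms small. In this sense $\mathcal H$ is critical for the scattering problem, although it is subcritical for the local one.

The existence theory in $\mathcal H$ is complete. D'Ancona, Foschi and Selberg \cite{DFS2} proved local well-posedness in a range of spaces containing $\mathcal H$. Gr\"unrock and Pecher \cite{GP} proved that the solutions are global, and Selberg and Tesfahun \cite{ST} proved uniqueness in $C_t\mathcal H$. These results do not describe the solution for large times.

Scattering has been known only for better data. For small, smooth and localized data it is part of the theory of quadratic Klein--Gordon equations in the plane \cite{SiT,OTT}; see \cite{DLMY} for $M=0$. Without weights, the best result known to us is due to Bejenaru and Borges \cite{BB}. They proved small data scattering for $0<m<2M$, about half a derivative above the charge class. For non-resonant quadratic Klein--Gordon systems without derivatives, Schottdorf \cite{Sch} reached the Lorentz invariant space $H^{1/2}$. For the system in $\R^{1+3}$ we refer to \cite{DFS3,BH,CH}.

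If the equation for $\phi$ is replaced by a static one, \eqref{DKG} becomes a Dirac equation with a Yukawa--Hartree nonlinearity. Tesfahun \cite{Te}, and independently Yang \cite{Ya}, proved small data scattering for that equation in $H^s(\R^3)$, $s>0$. Cho and Lee \cite{CL} treated $L^2(\R^2)$. The method of \cite{Te} is to expose the null structure of $\overline\psi\psi$ for massive waves, to prove bilinear $L^2$ estimates for free waves, and to pass to $V^2$ by interpolating between $U^2$ and $U^4$. We apply this method to the coupled system.

Our main result is the following.

\begin{theorem}\label{main}
Let $0<m<2M$. There is $\varepsilon>0$ such that if $\norm{(\psi_0,\phi_0,\phi_1)}_{\mathcal H}\le\varepsilon$, then the global solution of \eqref{DKG} satisfies
$$\norm{(\phi,\partial_t\phi)}_{L^\infty_t(H^{1/2}\times H^{-1/2})}+\norm{\phi}_{L^4(\R^{1+2})}\lesssim\norm{(\phi_0,\phi_1)}_{H^{1/2}\times H^{-1/2}}+\norm{\psi_0}_{L^2}^2$$
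and scatters in $\mathcal H$ to free waves as $t\to\pm\infty$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item An iteration in $U^2$ or $V^2$ cannot give Theorem \ref{main}. Let $m=M$. Take free waves $\psi$ and $\phi$, normalized in $L^2$ and $H^{1/2}$, with energies of opposite sign. Let their Fourier transforms be bumps on small rectangles of proportions $1\times\lambda^{-1}$ centred at $(\lambda,0)$ and $(-\lambda,0)$. Then $\phi\psi$ has size $\lambda^{-3/2}$ on a tube of volume $\lambda^4$, and its space-time frequency is near the origin. So its Duhamel integral has $V^2$ norm $\gtrsim\lambda^{1/2}$.

\item The new point in the proof is the treatment of such high$\times$high$\to$low interactions. Their output is concentrated along null planes and is polarized in the same null direction. We keep it in a separate atomic space. A Dirac wave acts on these atoms only through its flux across null planes, and the charge bounds this flux for every real potential $\phi$. The atoms are a variant of Tataru's null frame spaces \cite{Ta}, which were used for the cubic Dirac equation in \cite{BH2,BC}. Their removal is a partial normal form in the sense of Shatah \cite{Sh}.

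\item We make no claim about large data, about the masses $m\ge2M$, or about data below $\mathcal H$.
\end{enumerate}
\end{remark}

\subsection{Reformulation of Theorem \ref{main}}
Set $\beta=\sigma^3$, $\alpha=(\sigma^1,\sigma^2)$, $D=-i\nabla$, $\an\xi_\kappa=(\kappa^2+|\xi|^2)^{1/2}$, and
$$\D=-i\partial_t+\alpha\cdot D+M\beta,\qquad w=\an D_m^{\frac12}\phi+i\an D_m^{-\frac12}\partial_t\phi .$$
Then \eqref{DKG} reads
\begin{equation}\label{sys}
\D\psi=\phi\beta\psi,\qquad(-i\partial_t+\an D_m)w=\an D_m^{-\frac12}\an{\beta\psi,\psi},\qquad\phi=\an D_m^{-\frac12}\operatorname{Re}w .
\end{equation}
The projections $\Pi_\pm=\frac12\big(I\pm\an D_M^{-1}(\alpha\cdot D+M\beta)\big)$ satisfy $\D\Pi_\pm=(-i\partial_t\pm\an D_M)\Pi_\pm$. Theorem \ref{main} is equivalent to the following.

\begin{theorem}\label{main2}
Let $0<m<2M$, and let $\norm{\psi_0}_{L^2}+\norm{w_0}_{L^2}$ be sufficiently small. Then
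$$\norm w_{L^\infty_tL^2_x}+\norm\phi_{L^4}\lesssim\norm{w_0}_{L^2}+\norm{\psi_0}_{L^2}^2,$$
and the functions $e^{\pm it\an D_M}\Pi_\pm\psi(t)$ and $e^{it\an D_m}w(t)$ converge in $L^2$ as $t\to\infty$ and as $t\to-\infty$.
\end{theorem}

From \cite{DFS2,GP} we use the following facts. For $s\ge0$, data $(\psi_0,w_0)\in H^s\times H^s$ give a global solution of \eqref{sys} in $C(\R;H^s\times H^s)$. For $s=0$ it depends continuously on the data, uniformly on bounded time intervals.

In Section \ref{spaces} we introduce the function spaces. Section \ref{free} contains the linear and bilinear estimates and a trilinear consequence of them. In Section \ref{null} we describe the null structure and the polarized atoms. In Section \ref{reduction} we reduce Theorem \ref{main2} to three nonlinear estimates, which are proved in Sections \ref{pf1}--\ref{pf3}. The estimates for free waves are proved in Section \ref{pffree}.

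\section{Notation and function spaces}\label{spaces}

\subsection{Notation}
The letters $\lambda,\mu,K,R,N$ denote dyadic numbers $\ge1$. Constants may depend on $m$ and $M$. We write $\norm\cdot$ for the norm of $L^2_x$ or $L^2_{t,x}$, and $(u,v)=\int\an{u,v}\,dt\,dx$. The \emph{spectrum} of $u$ is the support of $\int e^{i(t\tau-x\cdot\xi)}u\,dt\,dx$.

Fix an even $\chi\in C_0^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$ and $0\le\chi\le1$. Let $P_{\le\lambda}=\chi(|D|/\lambda)$, $P_1=P_{\le1}$, and $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ for $\lambda>1$. We write $u_\lambda=P_\lambda u$. A \emph{multiplier} is a Fourier multiplier in $x$ with bounded measurable symbol.

A \emph{phase} is a function $h=\epsilon\an\cdot_\kappa$ with $\epsilon=\pm1$ and $\kappa\in\{m,M\}$. To it we attach
\begin{itemize}
\item the propagator $S_h(t)=e^{-ith(D)}$;
\item the direction $\omega_h(\xi)=\epsilon\xi/|\xi|$;
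\item the operator $Q_{<L}$ with symbol $\chi((\tau-h(\xi))/L)$, and $Q_{\ge L}=1-Q_{<L}$, for $L>0$;
\item for an arc $I\subset S^1$, the multiplier $P_I$ with symbol $\one_I(\omega_h(\xi))$.
\end{itemize}
Complex conjugation replaces $h$ by $-h$ and preserves directions. We let $\mathcal I_N$ be nested partitions of $S^1$ into $N$ equal arcs, and $\omega_I$ is the centre of $I$.

For $|\omega|\le1$ we set
$$\norm F_{q,r;\omega}=\norm{F(y+\omega\cdot x,x)}_{L^q_yL^r_x}.$$
For $\omega=0$ this is the norm of $L^q_tL^r_x$. For $\omega\in S^1$ the inner norm is taken over the null planes $t-\omega\cdot x=y$, and we write $\omega^\perp=(-\omega_2,\omega_1)$. The vectors
$$e_\omega=2^{-\frac12}(1,\omega_1+i\omega_2)^T,\qquad\omega\in S^1,$$
satisfy $(\alpha\cdot\omega)e_\omega=e_\omega$, $\beta e_\omega=e_{-\omega}$ and $e_\omega\perp e_{-\omega}$. For a spinor $u$ we put $u^\omega=\an{u,e_\omega}$.

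\subsection{$U^p$ and $V^p$ spaces}
A $U^p_h$-atom is a function $\sum_k\one_{[t_k,t_{k+1})}(t)S_h(t)g_k$ with $-\infty\le t_0<\dots<t_l\le\infty$ and $\sum\norm{g_k}^p\le1$. The corresponding atomic space is $U^p_h$. The space $V^p_h$ consists of the right-continuous $u:\R\to L^2$ for which
$$\norm u_{V^p_h}=\norm u_{L^\infty_tL^2_x}+\sup_{t_0<\dots<t_l}\Big(\sum_k\norm{S_h(-t_{k+1})u(t_{k+1})-S_h(-t_k)u(t_k)}^p\Big)^{\frac1p}$$
is finite. For such $u$ the function $S_h(-t)u(t)$ has limits at $\pm\infty$. We usually drop the index $h$.

We recall some standard facts from \cite{HHK,KTV}; allowing a nonzero limit at $-\infty$ only adds a free wave. Multipliers and the operators $Q_{<L}$ are bounded on $U^p$ and $V^p$, uniformly in $L$. For $2<p<q<\infty$ we have $U^2\subset V^2\subset U^p\subset U^q\subset L^\infty_tL^2_x$. Moreover,
\begin{equation}\label{mod}
\norm{Q_{\ge L}u}\lesssim L^{-\frac12}\norm u_{V^2},\qquad\norm{Q_{<L}u}_{V^q}\lesssim L^{\frac1q}\norm u_{L^q_tL^2_x}\quad(2\le q<\infty).
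\end{equation}

\subsection{The spaces $Y$ and $X$}
In the spirit of \cite{HTT} we build a square sum over small frequency cells into the norm. Define
$$\norm u_{Y_\lambda}^2=\norm u_{V^2}^2+\sum_{I\in\mathcal I_\lambda}\norm{Q_{<1/\lambda}P_Iu}_{V^2}^2,\qquad\norm u_Y^2=\sum_\lambda\norm{u_\lambda}_{Y_\lambda}^2 .$$
For a spinor, $\norm u_Y$ is the sum of the norms of $\Pi_\pm u$ for the phases $\pm\an\cdot_M$.

If the $u_j$ have boundedly overlapping Fourier supports, then $\norm{\sum u_j}_{V^2}^2\lesssim\sum\norm{u_j}_{V^2}^2$. We combine this with the splitting $u=Q_{<1/\lambda}u+Q_{\ge1/\lambda}u$, and apply both parts of \eqref{mod} to the second term. This gives
\begin{gather}
\norm u_{V^2}+\norm{\one_{[T,T')}u}_Y\lesssim\norm u_Y,\label{cut}\\
\sum_{I\in\mathcal I_N}\norm{Q_{<L}P_Iu}_{V^2}^2\lesssim\lambda L\norm u_{Y_\lambda}^2\qquad(N\lesssim\lambda,\ \lambda L\gtrsim1).\label{cells}
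\end{gather}

For spinors we also need the flux norm and a norm for test functions:
$$\norm u_E=\sup_{\omega\in S^1}\norm{u^{-\omega}}_{\infty,2;\omega},\qquad\norm v_X^2=\norm v_Y^2+\sum_\lambda\norm{v_\lambda}_E^2 .$$

\begin{lemma}[Flux]\label{flux}
Let $\phi$ be real and bounded, and let $\psi\in C(\R;H^2)$ solve $\D\psi=\phi\beta\psi$. Then $\norm\psi_E\le\norm{\psi(0)}$.
\end{lemma}

\begin{proof}
We have $\partial_t|\psi|^2+\nabla\cdot\an{\alpha\psi,\psi}=0$ and $|\psi|^2-\an{\alpha\cdot\omega\,\psi,\psi}=2|\psi^{-\omega}|^2$. Hence the charge in the half-plane $\{\omega\cdot x<t-y\}$ increases at the rate $2\int_{\omega\cdot x=t-y}|\psi^{-\omega}|^2$. Integrate in $t$.
\end{proof}

A \emph{test function} is a Schwartz function with compact spectrum.

\begin{lemma}[Duality]\label{dual}
Let $u$ and $w$ be bounded and continuous from $\R$ to $L^2$. With suprema over test functions,
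\begin{align*}
\norm u_Y&\lesssim\norm{u(0)}+\sup_{\norm v_X\le1}|(\D u,v)|,\\
\norm w_Y&\lesssim\norm{w(0)}+\sup_{\norm v_Y\le1}|((-i\partial_t+\an D_m)w,v)| .
\end{align*}
\end{lemma}

\begin{proof}
We prove the first estimate for $u=\Pi_+u$. The other cases are the same.

Let $a=\sum\one_{[t_k,t_{k+1})}S_h(t)g_k$ with finite $t_k$, $g_k=\Pi_+g_k$ and $\widehat g_k\in C_0^\infty$. As $L\to\infty$, $(\D u,Q_{<L}a)$ tends to $-i$ times the sum of the increments of $S_h(-t)u$ paired with the $g_k$. So the variations in $\norm u_Y$ are obtained by testing with $Q_{<L}v$, where $v$ is a finite sum
$$\sum_\lambda P_\lambda a_\lambda\qquad\text{or}\qquad\sum_\lambda\sum_{I\in\mathcal I_\lambda}Q_{<1/\lambda}P_\lambda a_{\lambda,I},\quad a_{\lambda,I}=P_Ia_{\lambda,I}.$$
Here the $a$'s are square summable multiples of $U^2$-atoms. Each $\norm{u_\lambda}_{L^\infty_tL^2_x}$ is bounded by $\norm{u_\lambda(0)}$ and the variation of $u_\lambda$. It dominates $(\sum_I\norm{Q_{<1/\lambda}P_Iu_\lambda(0)}^2)^{1/2}$. It therefore remains to show that $\norm{Q_{<L}v}_X\lesssim1$.

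The bound in $Y$ is immediate. By Lemma \ref{flux}, $\norm a_E\le1$ for a $U^2$-atom $a$. Also $\norm{Q_{<L}a}_E\lesssim1$, because $Q_{<L}a$ is an average of the atoms $S_h(s)a(\cdot-s)$. This settles the first sum.

For the second sum we show that, for fixed $\lambda$, the terms are almost orthogonal on each plane $t-\omega\cdot x=y$. On this plane the Fourier variables are $\tau-\omega\cdot\xi$ and $\nu=\omega^\perp\cdot\xi$. Let $\vartheta$ be the angle from $\omega$ to $\xi$. On the spectrum of the terms,
$$\tau-\omega\cdot\xi=\nu\tan(\vartheta/2)+O(1/\lambda).$$
If $|\nu|\ge1$, this determines $\vartheta$ up to $O(1/\lambda)$. If $|\nu|<1$, then $\vartheta$ is within $O(1/\lambda)$ of $0$ or $\pi$. In both cases only $O(1)$ arcs contribute to a given frequency.
\end{proof}

\section{Linear and bilinear estimates}\label{free}

\subsection{Linear estimates}
For $\omega\in S^1$ and $\omega'\in S^1\cup\{0\}$ put
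$$\rho_{\omega,\lambda}(\omega')=\lambda^{-1}+\lambda|\omega-\omega'|^2,\qquad d_{\omega'}(\xi)=|h(\xi)-\omega'\cdot\xi| .$$
Note that
\begin{equation}\label{dsize}
d_{\omega'}(\xi)\sim\an\xi^{-1}+\an\xi\,|\omega_h(\xi)-\omega'|^2 .
\end{equation}

\begin{lemma}[Strichartz estimates]\label{str}
Let $\frac1q+\frac1r=\frac12$, $2<p\le\min(q,r)$ and $\omega'\in S^1\cup\{0\}$. If $d_{\omega'}\sim d$ on the Fourier support of $u$, then
$$\norm{\an D^{-\frac12}u}_{q,r;\omega'}\lesssim d^{\frac1q-\frac1r}\norm u_{U^p}.$$
For every $u\in U^4$ we also have $\norm{\an D^{-1/2}u}_{L^4}\lesssim\norm u_{U^4}$.
\end{lemma}

The proof is in Section \ref{pffree}. We record two consequences. If $a$ and $c$ have frequencies $\lesssim\lambda$ and $\lesssim\mu$, and $p\le\frac83$, then
\begin{equation}\label{lowhigh}
\norm{ac}\le\norm a_{L^8_tL^{8/3}_x}\norm c_{L^{8/3}_tL^8_x}\lesssim\lambda^{\frac14}\mu^{\frac34}\norm a_{U^p}\norm c_{U^p}.
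\end{equation}
Next, suppose that $\lambda/R\lesssim\an\xi\lesssim\lambda$ and $|\omega_h(\xi)-\omega|\lesssim R/\lambda$ on the Fourier support of $u$. By \eqref{dsize}, $R^{-3}\lesssim d_{\omega'}/\rho_{\omega,\lambda}(\omega')\lesssim R^3$ there. Hence
\begin{equation}\label{locstr}
\norm{\an D^{-\frac12}u}_{q,r;\omega'}\lesssim R^2\rho_{\omega,\lambda}(\omega')^{\frac1q-\frac1r}\norm u_{V^2}.
\end{equation}

\subsection{Bilinear estimates}
Let $0<\eta\le\frac1{16}$; its value is fixed in Section \ref{null}. The next lemma is a Klein--Gordon estimate of the type found in \cite{FK,Te}. It is also proved in Section \ref{pffree}.

\begin{lemma}\label{bil}
There is $p\in(2,\frac83)$ with $1-\frac2p\le\eta$ for which the following holds. Let $u_j\in U^p_{h_j}$, $j=1,2$, have frequencies $\lesssim\lambda_j$ and Fourier supports in convex sets $\Sigma_j$. Suppose that for some unit vector $\mathbf e$,
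$$|\mathbf e\cdot(\nabla h_1(\xi_1)-\nabla h_2(\xi_2))|\ge\vartheta\quad\text{on }\Sigma_1\times\Sigma_2 .$$
Then, with $B=(\mu/\vartheta)^{\frac{1-\eta}2}(\lambda_1\lambda_2)^{\frac\eta2}$,
$$\norm{P_{\le\mu}(u_1u_2)}\lesssim B\norm{u_1}_{U^p}\norm{u_2}_{U^p}.$$
The projection can be omitted if $\lambda_2\lesssim\mu$.
\end{lemma}

We apply it after a Whitney decomposition of $S^1\times S^1$. Fix $\lambda$ and a large constant $C_0$. Call $I,J\in\mathcal I_N$ \emph{close} if $\dist(I,J)\le C_0|I|$. Let $\mathcal P_1$ be the set of close pairs in $\mathcal I_\lambda$. For $2\le K\le\lambda$, let $\mathcal P_K$ be the set of pairs in $\mathcal I_{2\lambda/K}$ that are not close but have close parents.

The sets $I\times J$ with $(I,J)\in\bigcup_K\mathcal P_K$ partition $S^1\times S^1$. Each arc belongs to $O(1)$ pairs of $\mathcal P_K$, and $\dist(I,J)\sim K/\lambda$ if $K\ge2$. A pair with $K\ge2$ is called \emph{wide} if $\dist(I,J)>1$; then $K\sim\lambda$. All other pairs are \emph{narrow}.

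\begin{corollary}\label{cor}
Let $(I,J)\in\mathcal P_K$, let $a=P_Ia$ and $b=P_Jb$ have frequencies $\sim\lambda$, and let $\mu\lesssim\lambda$. Suppose that $C_0$ is large in terms of the constants in these two relations. Put $B=(\lambda\mu/K)^{1/2}(\lambda K/\mu)^\eta$.
\begin{enumerate}[(i)]
\item The Fourier support of $ab$ lies in the strip $|\omega_J^\perp\cdot\xi|\lesssim K$, and
$$\norm{P_{\le\mu}(ab)}\lesssim(\mu K)^{\frac12}\norm a\,\norm b_{L^\infty_tL^2_x}.$$
\item If $K\ge2$, then $\norm{P_{\le\mu}(ab)}\lesssim B\norm a_{U^p}\norm b_{U^p}$.
\item Let $K\ge2$ and let the pair be narrow. Suppose that $c\ne0$ has frequency $\lesssim\mu$, and that each of its frequencies is minus the sum of a frequency of $a$ and a frequency of $b$. Then $K\lesssim\mu$ and $\norm{ac}\lesssim B\norm a_{U^p}\norm c_{U^p}$. The same holds for $bc$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) is Bernstein's inequality.

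For (ii), take $\mathbf e$ parallel to $\omega_I-\omega_J$. Then $\mathbf e\cdot\omega\gtrsim K/\lambda$ on $I$ and $\mathbf e\cdot\omega\le0$ on $J$. So Lemma \ref{bil} applies with $\vartheta\sim K/\lambda$, where $\Sigma_1$ is the intersection of a disc with a half-plane and $\Sigma_2$ is a half-plane.

For (iii), take $\mathbf e=\omega_I^\perp$. On the sector of $a$ we have $|\mathbf e\cdot\nabla h_a|\le|I|$ and $|\mathbf e\cdot\xi|\lesssim\lambda|I|$. On the support of $\widehat b$, $\mathbf e\cdot\xi$ has a fixed sign and size $\gtrsim\lambda\dist(I,J)\ge C_0\lambda|I|$. The same is therefore true on the support of $\widehat c$. Hence $K\lesssim\mu$, and $|\mathbf e\cdot\nabla h_c|\gtrsim\lambda\dist(I,J)/\mu\gg|I|$. Apply Lemma \ref{bil} with $\vartheta\sim K/\mu$.
\end{proof}

\subsection{A trilinear estimate}
The following lemma contains all the summations over angles that are needed for direct estimates.

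\begin{lemma}\label{tri}
Let $a,b,c$ be scalar functions with norms $\lesssim1$ in $V^2_{h_a},V^2_{h_b},V^2_{h_c}$, one of them in $L^1_tL^2_x$. Suppose that $a$ and $b$ have frequencies $\sim\lambda$, and that $c$ has frequency $\an\xi\sim\mu\lesssim\lambda$. For $(I,J)$ in a subset $\mathcal P$ of $\mathcal P_K$, let $a_{IJ},b_{IJ},c_{IJ}$ arise from $P_Ia$, $P_Jb$, $c$ by uniformly bounded multipliers. Assume that
$$|h_a(\xi_a)+h_b(\xi_b)+h_c(\xi_c)|\ge8L$$
whenever $\xi_a,\xi_b,\xi_c$ lie in their Fourier supports and have sum zero. Write
$$\sum_{\mathcal P}\Big|\int a_{IJ}b_{IJ}c_{IJ}\,dt\,dx\Big|=L^{-\frac12}(\lambda\mu)^{\frac12}\,\mathbf S .$$
Then:
\begin{enumerate}[(i)]
\item $\mathbf S\lesssim K^{-1/4}(\lambda/\mu)^{2\eta}$, if $K\ge2$ and the pairs are narrow.
\item $\mathbf S\lesssim(\mu/\lambda)^{1/8}$, if the pairs are wide. The same bound holds for all pairs if $c_{IJ}$ is replaced by $Q_{<L}c_{IJ}$.
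\item $\mathbf S\lesssim R^{-1/2}(\lambda/\mu)^\eta+(\mu/\lambda)^{1/8}$, if $K\le R$ and $\min(\norm a,\norm b)\lesssim\lambda^{1/2}/R$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may restrict $c_{IJ}$ to the frequencies that contribute. These lie in the strip of Corollary \ref{cor}(i). On $\an\xi\sim\mu$ the strips have overlap $O(\lambda/\mu)$.

Put $[u]=\norm u_{U^p}+L^{1/2}\norm{Q_{\ge L}u}$. Suppose that bounded multipliers $\mathfrak m_j$ have supports with overlap at most $n$. Then $\sum_j[\mathfrak m_ju]^p\lesssim n\norm u_{V^2}^p$. For the $U^p$ part this is checked on atoms, and for the other part it follows from \eqref{mod}. Also $\sup_j[\mathfrak m_ju]\lesssim\norm u_{V^2}$. H\"older's inequality with exponents $p$, $p$ and $p/(p-2)\ge p$ now gives
\begin{equation}\label{holder}
\sum_{\mathcal P}[a_{IJ}][b_{IJ}][c_{IJ}]\lesssim(\lambda/\mu)^\eta .
\end{equation}

Drop the indices, and write $u^l=Q_{<L}u$ and $u^h=Q_{\ge L}u$. By hypothesis $\int a^lb^lc^l=0$. Hence
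$$\int abc=\int ab\,c^h+\int a^hb\,c^l+\int a^lb^hc^l .$$
In each term we put the factor of high modulation in $L^2$, and the product of the other two in $L^2$.

By \eqref{lowhigh} and \eqref{holder}, the last two terms always contribute $\lesssim(\mu/\lambda)^{1/8}$ to $\mathbf S$. This proves the second claim in (ii). For wide pairs, Corollary \ref{cor}(ii) has $B\sim\mu^{1/2-\eta}\lambda^{2\eta}$, which gives the first claim in (ii). For (i), use Corollary \ref{cor}(ii) on the first term and Corollary \ref{cor}(iii) on the other two.

For (iii), suppose for instance that $\norm a\lesssim\lambda^{1/2}/R$. Then \eqref{holder} remains true if $R\lambda^{-1/2}\norm{a_{IJ}}$ is added to $[a_{IJ}]$. Now use Corollary \ref{cor}(i) on the first term.
\end{proof}

\section{Null structure and polarized atoms}\label{null}

\subsection{Null structure}
For every $\omega\in S^1$,
\begin{equation}\label{nullform}
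\beta u=u^\omega e_{-\omega}+u^{-\omega}e_\omega,\qquad\an{\beta u,v}=u^\omega\,\overline{v^{-\omega}}+u^{-\omega}\,\overline{v^\omega}.
\end{equation}
For $h=\pm\an\cdot_M$, the symbol $\Pi_\pm(\xi)$ differs by $O(\an\xi^{-1})$ from the projection onto $e_{\omega_h(\xi)}$. Therefore
\begin{equation}\label{small}
|(\Pi_\pm(\xi)z)^{-\omega}|\lesssim\big(|\omega_h(\xi)-\omega|+\an\xi^{-1}\big)|z| .
\end{equation}
Let $u$ and $v$ each lie in the range of $\Pi_+$ or $\Pi_-$, and suppose that the bracket in \eqref{small} is $\lesssim\Theta$ on both Fourier supports. Then $\an{\beta u,v}$ is $\Theta$ times a finite sum of products of components of $u$ and $\overline v$, acted on by bounded multipliers. This is the null structure of \cite{DFS3}, in the massive form used in \cite{BH,Te}.

The condition on the masses enters only through the next lemma, a version of which is in \cite{BH}.

\begin{lemma}\label{res}
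Let $h_0=\pm\an\cdot_m$, let $h_j=\epsilon_j\an\cdot_M$ for $j=1,2$, and let $\xi_0=\xi_2-\xi_1$. Put
$$\Theta=|\omega_{h_1}(\xi_1)-\omega_{h_2}(\xi_2)|+\an{\xi_1}^{-1}+\an{\xi_2}^{-1},\qquad G=\an{\xi_1}\an{\xi_2}\Theta^2 .$$
Then $\Omega=h_0(\xi_0)+h_1(\xi_1)-h_2(\xi_2)$ satisfies $|\Omega|\gtrsim\min(G/\an{\xi_0},G^{1/2})$.
\end{lemma}

\begin{proof}
Let $G'=\an{\xi_1}_M\an{\xi_2}_M-\epsilon_1\epsilon_2\,\xi_1\cdot\xi_2$. Then $G'\ge M^2$ and $G'\sim G$. Moreover,
$$\Omega(\Omega-2h_0)=(h_1-h_2)^2-h_0^2=2M^2-m^2-2\epsilon_1\epsilon_2G'.$$
Since $0<m<2M$, the right side has modulus $\sim G'$ for both signs of $\epsilon_1\epsilon_2$.
\end{proof}

\subsection{Polarized atoms}
Write $\partial_\omega=\partial_t+\omega\cdot\nabla$. Since $(\alpha\cdot\omega^\perp)e_\omega=-ie_{-\omega}$, every scalar function $f$ satisfies
\begin{equation}\label{key}
\D(fe_\omega)=(M-\omega^\perp\cdot\nabla)f\;e_{-\omega}-i\,\partial_\omega f\;e_\omega .
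\end{equation}
Thus a source polarized along $e_{-\omega}$ is absorbed by $fe_\omega$, up to an error which is small if the source varies slowly in the null direction $(1,\omega)$.

Let
$$\Gamma_{\omega,\lambda}=\{|\xi|\le\lambda,\ |\tau-\omega\cdot\xi|\le c_0/\lambda\}.$$
We take $c_0=c_0(M)\le1$ so small that $\an\xi_M-|\tau|\gtrsim1/\lambda$ on this set. By \eqref{mod}, if $F\in L^1_tL^2_x$ has spectrum in $\Gamma_{\omega,\lambda}$, then
\begin{equation}\label{off}
|(F,v)|\lesssim\lambda^{\frac12}\norm F\,\norm v_Y .
\end{equation}

\begin{definition}
An $(\omega,\lambda)$-\emph{atom} is a scalar function $g\in L^1_tL^2_x$ with spectrum in $\Gamma_{\omega,\lambda}$ such that
\begin{equation}\label{atom}
\norm g_{s,s';\omega'}\le\lambda^{\frac12}\rho_{\omega,\lambda}(\omega')^{\frac1s-\frac1{s'}}\qquad\text{for all }\tfrac87\le s\le8,\ \omega'\in S^1\cup\{0\}.
\end{equation}
Here $s'$ is the conjugate exponent. To $g$ we associate
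$$f=(M-\omega^\perp\cdot\nabla)^{-1}g=\int_0^\infty e^{-Mz}g(t,x+z\omega^\perp)\,dz .$$
We call $ge_{-\omega}$ a \emph{source atom} and $fe_\omega$ a \emph{solution atom}. The spaces $\mathcal A$ and $W$ consist of the $\ell^1$ combinations of source atoms and of solution atoms, respectively, with the atomic norms.
\end{definition}

\begin{lemma}\label{atomprop}
Let $g$ be an $(\omega,\lambda)$-atom. Then $f$ and $\lambda\partial_\omega f$ satisfy \eqref{atom} up to a constant, and
\begin{equation}\label{fbound}
\norm f_{q,r;\omega'}\lesssim\lambda^{\frac12}\rho_{\omega,\lambda}(\omega')^{\frac1q-\frac1r}\qquad(2\le q,r\le\infty,\ \omega'\in S^1\cup\{0\}).
\end{equation}
Moreover:
\begin{enumerate}[(i)]
\item $\norm f_{4/3,4;\omega}+\norm f_{2,\infty;\omega}+\norm{fe_\omega}_E\lesssim1$.
\item $|(\partial_\omega f\,e_\omega,v)|\lesssim\norm v_Y$.
\item $|(\Psi,\D(fe_\omega))|\lesssim\norm\Psi_W$.
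\item $\sum_\mu\norm{f_\mu}_{L^\infty_tL^2_x}^2\lesssim1$, and $\norm{\Pi_\pm f_\mu e_\omega}_{V^4}\lesssim\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $f$ and $\lambda\partial_\omega f$ are convolutions of $g$ with measures of bounded mass. This gives the first claim.

Let $\mathcal L$ be the boost that multiplies $t-\omega\cdot x$ by $\lambda$ and divides $t+\omega\cdot x$ by $\lambda$. By the condition on the spectrum, $f=(k\circ\mathcal L)*g$, where $k$ is a rotation of a fixed bounded, rapidly decreasing function. In the coordinates $(\tilde t,\tilde x)=\mathcal L(t,x)$ we have
$$t-\omega'\cdot x=\varrho\,(\tilde t-\omega''\cdot\tilde x),\qquad|\omega''|\le1,\quad\varrho\sim\rho_{\omega,\lambda}(\omega').$$
So $\norm{k\circ\mathcal L}_{q,r;\omega'}=\varrho^{1/q-1/r}\norm k_{q,r;\omega''}$ for all $q,r$. Since $\norm g\le\lambda^{1/2}$, Young's inequality gives \eqref{fbound}.

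Now note that $\rho_{\omega,\lambda}(\omega)=\lambda^{-1}$, and that for $\omega'\in S^1$
\begin{equation}\label{pol}
\big(|\an{e_\omega,e_{-\omega'}}|+\lambda^{-1}\big)\,\lambda^{\frac12}\rho_{\omega,\lambda}(\omega')^{-\frac12}\lesssim1 .
\end{equation}
This gives (i). Part (ii) follows from \eqref{off}, because $\norm{\partial_\omega f}\lesssim\lambda^{-1/2}$.

For (iii), let $\Psi=f'e_{\omega'}$ be a solution atom. By \eqref{key}, (i) and \eqref{pol},
$$|(\Psi,\D(fe_\omega))|\le\norm{f'}_{\frac43,4;\omega'}\big(|\an{e_{\omega'},e_{-\omega}}|\,\norm g_{4,\frac43;\omega'}+\norm{\partial_\omega f}_{4,\frac43;\omega'}\big)\lesssim1 .$$

In (iv), for each $\xi$ the variable $\tau$ lies in an interval of length $O(1/\lambda)$. So $\norm{f_\mu}_{L^\infty_tL^2_x}\lesssim\lambda^{-1/2}\norm{f_\mu}$, which gives the first bound. Next, \eqref{atom} with $\omega'=0$ gives $\norm f_{L^4_tL^{4/3}_x}\lesssim1$. Hence $\norm{f_\mu}_{L^4_tL^2_x}\lesssim\mu^{1/2}$. The modulation of $f_\mu$ is $\lesssim\mu$, so the second bound follows from \eqref{mod}.
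\end{proof}

We recognize atoms by the following criterion. Here and below, the exponents $C$ in $R^C$ are absolute constants.

\begin{lemma}\label{crit}
Let $\mu\le c_1\lambda/R^2$, with $c_1$ sufficiently small. Suppose that $G\in L^1_tL^2_x$ has spectrum in $\{|\xi|\le2\mu,\ |\tau-\omega\cdot\xi|\lesssim R^2/\lambda\}$, and that
\begin{align}
\norm G_{s,s';\omega'}&\lesssim R^C\lambda^{\frac12}\rho_{\omega,\lambda}(\omega')^{\frac1s-\frac1{s'}}\qquad(s\in\{\tfrac{16}{15},16\},\ \omega'\in S^1\cup\{0\}),\label{c1}\\
\norm G&\lesssim R^C\lambda^{\frac12}(\mu/\lambda)^{\frac14}.\label{c2}
\end{align}
Then $G$ is an atom with direction $\omega$, multiplied by a constant $\lesssim R^{C'}(\mu/\lambda)^{1/28}$. The exponent $C'$ depends only on $C$.
\end{lemma}

\begin{proof}
The spectrum lies in $\Gamma_{\omega,\lambda'}$ for some $\lambda'\sim\lambda/R^2$. Replacing $\lambda$ by $\lambda'$ in the bounds costs a power of $R$. Each $s\in[\frac87,8]$ is reached by interpolating \eqref{c1} with \eqref{c2}, with weight at least $\frac17$ on \eqref{c2}.
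\end{proof}

We now fix the parameters. The dyadic constant $c_1$ is small enough for the two applications of Lemma \ref{crit} in Sections \ref{pf2} and \ref{pf3}. The integer $n\ge2$ satisfies $n\ge56C'$ for both of them. We set $\eta=1/(16n)$ and
$$\mu_R=c_1\lambda R^{-n}.$$
For $\mu\le\mu_1$, let $R(\mu)$ be the largest $R$ with $\mu\le\mu_R$. Then $R(\mu)\sim(\lambda/\mu)^{1/n}$. For $\mu\le\mu_R$, the constant in Lemma \ref{crit} is $\lesssim(\mu/\lambda)^{1/56}$.

\section{Reduction of Theorem \ref{main2} to nonlinear estimates}\label{reduction}

A \emph{potential} is a function $\phi=\an D_m^{-1/2}w$, where $w$ is compactly supported in time, belongs to $L^\infty_tH^k_x$ for every $k$, and belongs to $Y$ for one of the phases $\pm\an\cdot_m$. We write $\norm\phi_Z=\norm w_Y$ and $\norm{\phi_\lambda}_{Z_\lambda}=\norm{w_\lambda}_{Y_\lambda}$. By Lemma \ref{str},
\begin{equation}\label{L4}
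\norm\phi_{L^4}^2+\sum_\lambda\norm{\phi_\lambda}_{L^4}^2\lesssim\norm\phi_Z^2 .
\end{equation}

We separate the high$\times$high$\to$low interactions by writing
\begin{equation}\label{split}
(\phi\beta u,v)=\mathcal T(\phi,u,v)+\sum_\lambda(H_\lambda(\phi,u),v)+\sum_\lambda(u,H_\lambda(\overline\phi,v)),
\end{equation}
where
$$\mathcal T(\phi,u,v)=\sum_{c_1<\lambda_1/\lambda_2<1/c_1}(\phi\beta u_{\lambda_1},v_{\lambda_2}),\qquad H_\lambda(\phi,u)=\sum_{1\le\mu\le c_1\lambda}P_\mu(\phi\beta u_\lambda).$$
In the next three lemmas $\phi$ is a potential and $u,v\in Y$.

\begin{lemma}\label{K1}
We have $|\mathcal T(\phi,u,v)|\lesssim\norm\phi_Z\norm u_Y\norm v_Y$.
\end{lemma}

\begin{lemma}\label{K2}
We can write $H_\lambda(\phi,u)=F+\sum c_jA_j$, a finite sum in which the $A_j$ are source atoms, such that
$$\sup_{\norm v_Y\le1}|(F,v)|+\sum|c_j|\lesssim\sum_{\lambda'\sim\lambda}\norm{\phi_{\lambda'}}_{Z_{\lambda'}}\norm{u_\lambda}_{Y_\lambda}.$$
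\end{lemma}

\begin{lemma}\label{K3}
If $\Psi$ is a solution atom, then $\phi\beta\Psi=F+A$, where $\norm A_{\mathcal A}\lesssim\norm\phi_Z$ and $|(F,v)|\lesssim\norm\phi_Z\norm v_X$ for all test functions $v$.
\end{lemma}

These lemmas give the following bounds for the linear Dirac equation.

\begin{proposition}\label{linear}
There is $\delta>0$ with the following property. Let $\phi$ be the real part of a potential of norm at most $\delta$. Let $\psi\in C(\R;H^2)$ solve $\D\psi=\phi\beta\psi$, with $\psi(0)=\psi_0$. Then
\begin{equation}\label{psibound}
\norm\psi_{Y+W}\lesssim\norm{\psi_0},
\end{equation}
and for every potential $\varphi$,
\begin{equation}\label{density}
\Big|\int\varphi\,\an{\beta\psi,\psi}\,dt\,dx\Big|\lesssim\norm\varphi_Z\norm{\psi_0}^2 .
\end{equation}
\end{proposition}

\subsection{Proof of Proposition \ref{linear}}
Since $\D\psi\in L^1_tL^2_x$, Lemma \ref{dual} shows that $\psi\in Y$. Thus $\mathbf N=\norm\psi_{Y+W}+\norm{\psi_0}$ is finite. Write $\psi=u+\Psi$ with $\norm u_Y+\norm\Psi_W\le2\mathbf N$.

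\subsubsection*{Step 1: Pairing $u$ with a source atom}
We claim that
\begin{equation}\label{pair}
|(u,ge_{-\omega})|\lesssim\mathbf N
\end{equation}
for every source atom. By \eqref{key} and $u=\psi-\Psi$,
$$(u,ge_{-\omega})=(\psi,\D(fe_\omega))-(\Psi,\D(fe_\omega))+(u,i\partial_\omega f\,e_\omega).$$
The last two terms are $O(\mathbf N)$ by Lemma \ref{atomprop}(ii),(iii). In the first term we integrate by parts. This is allowed because $f$ and its derivatives belong to $L^1_tL^2_x$. The equation for $\psi$ then gives
$$|(\psi,\D(fe_\omega))|=|(\phi\beta\psi,fe_\omega)|\le\norm\phi_{L^4}\norm{\psi^{-\omega}}_{\infty,2;\omega}\norm f_{\frac43,4;\omega}\lesssim\delta\norm{\psi_0},$$
by \eqref{L4}, Lemma \ref{flux} and Lemma \ref{atomprop}(i). This proves \eqref{pair}.

Together with Lemma \ref{K2} and the Cauchy--Schwarz inequality in $\lambda$, it follows that for every potential $\varphi$ and every $v\in Y$,
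\begin{equation}\label{Hpair}
\sum_\lambda|(u,H_\lambda(\varphi,v))|\lesssim\mathbf N\,\norm\varphi_Z\norm v_Y .
\end{equation}

\subsubsection*{Step 2: Proof of \eqref{psibound}}
The function $\phi$ is the average of a potential and its conjugate, and we treat the two alike. We apply Lemma \ref{K3} to $\phi\beta\Psi$, and \eqref{split} to $\phi\beta u$. The three terms in \eqref{split} are handled by Lemma \ref{K1}, Lemma \ref{K2} and \eqref{Hpair}. We obtain
$$\D\psi=F+\sum c_jg_je_{-\omega_j},\qquad\sum|c_j|\lesssim\delta\mathbf N,\qquad|(F,v)|\lesssim\delta\mathbf N\norm v_X$$
for all test functions $v$.

Let $\widetilde\Psi=\sum c_jf_je_{\omega_j}$. Then $\norm{\widetilde\Psi}_W\lesssim\delta\mathbf N$, and by Lemma \ref{atomprop}(iv) the series converges uniformly in $L^2_x$. By \eqref{key},
$$\D(\psi-\widetilde\Psi)=F+i\sum c_j\,\partial_{\omega_j}f_j\,e_{\omega_j}.$$
Lemma \ref{dual} and Lemma \ref{atomprop}(ii) give $\norm{\psi-\widetilde\Psi}_Y\lesssim\norm{\psi_0}+\delta\mathbf N$. Hence $\mathbf N\lesssim\norm{\psi_0}+\delta\mathbf N$, and \eqref{psibound} follows for small $\delta$.

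\subsubsection*{Step 3: Proof of \eqref{density}}
The integral equals
$$(\varphi\beta u,u)+(\varphi\beta\Psi,\psi)+(\varphi\beta u,\Psi).$$
The first term is $O(\norm\varphi_Z\mathbf N^2)$ by \eqref{split}, Lemma \ref{K1} and \eqref{Hpair}. For the other two, H\"older's inequality as in Step 1 gives
$$|(\varphi\beta\Psi,v)|+|(\varphi\beta v,\Psi)|\lesssim\norm\varphi_{L^4}\norm\Psi_W\norm v_E .$$
Finally, $\norm\psi_E\le\norm{\psi_0}$ and $\norm u_E\le\norm\psi_E+\norm\Psi_E\lesssim\mathbf N$. Since $\mathbf N\lesssim\norm{\psi_0}$, this proves \eqref{density}.\qed

\subsection{Proof of Theorem \ref{main2}}
Assume first that the data belong to every $H^k$. For $T\ge0$, let $\psi_T$ and $w_T$ agree with $\psi$ and $w$ on $[-T,T]$ and be free waves outside this interval. Then $\D\psi_T=\one_{[-T,T)}\phi\,\beta\psi_T$.

By Lemma \ref{dual}, the function $T\mapsto\norm{w_T}_Y$ is continuous, and its value at $T=0$ is $\lesssim\norm{w_0}$. As long as it is small, \eqref{cut} shows that Proposition \ref{linear} applies to $\psi_T$. We then use Lemma \ref{dual}, and \eqref{density} with $\varphi=\one_{[-T,T)}\an D_m^{-1/2}\overline v$. This gives
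$$\norm{w_T}_Y\lesssim\norm{w_0}+\norm{\psi_0}^2 .$$
For small data, a continuity argument shows that this bound and \eqref{psibound} hold for all $T$. With \eqref{cut} and Lemma \ref{atomprop}(iv), we obtain on letting $T\to\infty$
\begin{equation}\label{final}
\begin{gathered}
\norm w_{V^2}\lesssim\norm{w_0}+\norm{\psi_0}^2,\\
\sum_\mu\norm{\psi_\mu}_{L^\infty_tL^2_x}^2\lesssim\norm{\psi_0}^2,\qquad\norm{\Pi_\pm\psi_\mu}_{V^4}\lesssim\mu\norm{\psi_0}.
\end{gathered}
\end{equation}
These inequalities are preserved under convergence in $L^2$ at each time. By continuous dependence, they hold for all small data in $L^2\times L^2$.

The first inequality gives the limits of $e^{it\an D_m}w(t)$ and, by Lemma \ref{str}, the $L^4$ bound for $\phi$. The third gives the limits of $e^{\pm it\an D_M}\Pi_\pm\psi_\mu(t)$ for each $\mu$. The second shows that $\sum_\mu\psi_\mu$ converges in $L^2$ uniformly in $t$. Hence $e^{\pm it\an D_M}\Pi_\pm\psi(t)$ has limits as well.\qed

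\section{Proof of Lemma \ref{K1}}\label{pf1}

We may assume that $u$ and $v$ each lie in the range of $\Pi_+$ or $\Pi_-$. By the Cauchy--Schwarz inequality, it suffices to show for $\lambda_1\sim\lambda_2\sim\lambda$ that
$$\Big|\sum_{\mu\lesssim\lambda}(\phi_\mu\beta u_{\lambda_1},v_{\lambda_2})\Big|\lesssim1$$
when $\norm\phi_Z=\norm{u_{\lambda_1}}_{V^2}=\norm{v_{\lambda_2}}_{V^2}=1$.

We decompose the directions of the two spinors according to the families $\mathcal P_K$. By \eqref{nullform} and \eqref{small}, a pair in $\mathcal P_K$ carries a factor $K/\lambda$. We apply Lemma \ref{tri} with $a$ and $b$ components of $u_{\lambda_1}$ and $\overline{v_{\lambda_2}}$, and with $c=\mu^{1/2}\phi_\mu$. In Lemma \ref{res} we have $G\sim K^2$.

\subsection{Wide pairs}
Lemma \ref{res} allows $L\sim\lambda$. By Lemma \ref{tri}(ii) the contribution is
$$\lesssim\mu^{-\frac12}\lambda^{-\frac12}(\lambda\mu)^{\frac12}(\mu/\lambda)^{\frac18}=(\mu/\lambda)^{\frac18}.$$
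There are $O(1)$ values of $K$, and the bound is summable in $\mu$.

\subsection{Narrow pairs with $K\ge2$}
By Corollary \ref{cor}(iii) we may assume $K\lesssim\mu$. So we can take $L\sim K^2/\mu$, and
\begin{equation}\label{w1}
\mu^{-\frac12}\,\frac K\lambda\,L^{-\frac12}(\lambda\mu)^{\frac12}\sim(\mu/\lambda)^{\frac12}.
\end{equation}
By Lemma \ref{tri}(i) the contribution is $\lesssim K^{-1/4}(\mu/\lambda)^{1/2-2\eta}$. This is summable in $K$ and $\mu$.

\subsection{The case $K=1$}
We take $L=L_\mu\sim1/\mu$, so that \eqref{w1} still holds. The contribution of $Q_{<L_\mu}\phi_\mu$ is summable in $\mu$ by Lemma \ref{tri}(ii).

The rest is $\phi^h=\sum_{\mu\lesssim\lambda}Q_{\ge L_\mu}\phi_\mu$. By \eqref{mod} and orthogonality, $\norm{\phi^h}\lesssim\norm\phi_Z$. For uniformly bounded multipliers $\mathfrak m_I$ we have
$$\Big\Vert\Big(\sum_{I\in\mathcal I_\lambda}|\mathfrak m_IP_Iu_{\lambda_1}|^2\Big)^{\frac12}\Big\Vert_{L^4}\lesssim\lambda^{\frac12}\norm{u_{\lambda_1}}_{U^4}.$$
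For free waves this follows from Lemma \ref{str} and Minkowski's inequality, and it extends at once to atoms. The same estimate holds for $v_{\lambda_2}$. With the factor $1/\lambda$ from the null structure, we get
$$\Big\Vert\sum_{(I,J)\in\mathcal P_1}\an{\beta P_Iu_{\lambda_1},P_Jv_{\lambda_2}}\Big\Vert\lesssim1 .$$
Pairing this with $\phi^h$ completes the proof.\qed

\section{Proof of Lemma \ref{K2}}\label{pf2}

We may assume that $c_1\lambda\ge1$, and that $u$ lies in the range of $\Pi_+$ or $\Pi_-$. Only the pieces $\phi_{\lambda'}$ with $\lambda/8\le\lambda'\le8\lambda$ contribute, so the Whitney constant $C_0$ in this section does not depend on $c_1$. Fix such a $\lambda'$. We write $\phi$ and $u$ for $\phi_{\lambda'}$ and $u_\lambda$, and normalize $\norm\phi_{Z_{\lambda'}}=\norm u_{Y_\lambda}=1$.

Define
$$\mathcal N_{\le R}=\sum_{K\le R}\ \sum_{(I,J)\in\mathcal P_K}Q_{<R^2/\lambda}P_I\phi\cdot\beta\,Q_{<R^2/\lambda}P_Ju .$$
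Let $\mathcal N_1=\mathcal N_{\le1}$, and $\mathcal N_R=\mathcal N_{\le R}-\mathcal N_{\le R/2}$ for $R\ge2$. Then
\begin{equation}\label{tele}
P_{\le\mu_1}(\phi\beta u)=\sum_{\mu\le\mu_1}P_\mu\big(\phi\beta u-\mathcal N_{\le R(\mu)}\big)+\sum_{R:\,\mu_R\ge1}P_{\le\mu_R}\mathcal N_R .
\end{equation}
Since $R\le c_1\lambda$ here, all pairs that occur in $\mathcal N_{\le R}$ are narrow.

\subsection{The first sum in \eqref{tele}}
Fix $\mu$, and let $R=R(\mu)$. Let $v$ lie in the range of $\Pi_+$ or $\Pi_-$, with phase $h_2$ and $\norm v_Y=1$. We show that
\begin{equation}\label{good}
|(\phi\beta u-\mathcal N_{\le R},v_\mu)|\lesssim(\mu/\lambda)^{\frac1{8n}} .
\end{equation}
The first sum in \eqref{tele} can then be included in $F$. We apply Lemma \ref{tri} with $a=\lambda^{1/2}\phi$, and with $b$ and $c$ components of $u$ and $\overline{v_\mu}$.

For a wide pair, the phases of $\phi$ and $u$ have the same sign, because their frequencies are almost opposite. So we can take $L\sim\lambda$. By Lemma \ref{tri}(ii), these pairs contribute $\lesssim(\mu/\lambda)^{1/2}$.

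For a narrow pair we may assume that $K\lesssim\mu$, and that $v_\mu$ has Fourier support in the strip $|\omega_J^\perp\cdot\xi|\lesssim K$. We split $v_\mu$ into two parts, according to the sign of $\omega_{h_2}(\xi)\cdot\omega_J$. Let
$$\Theta=K/\mu\quad\text{on the part where this is nonnegative},\qquad\Theta=1\quad\text{on the other part}.$$
By \eqref{small} with $\omega=\omega_J$, the null structure gives a factor $\Theta$ on each part.

The quantity called $\Theta$ in Lemma \ref{res} is also bounded below by a multiple of this one. This is clear on the second part, and when $K=1$. On the first part with $K\ge2$, it follows from the law of sines:
$$|\xi_2|\sin\angle(\xi_1,\xi_2)=|\xi_0|\sin\angle(\xi_0,\xi_1)\gtrsim K .$$
So we can take $L\sim\mu\Theta^2$. On both parts,
$$\lambda^{-\frac12}\,\Theta\,L^{-\frac12}(\lambda\mu)^{\frac12}\sim1 .$$

For $K>R$ we use Lemma \ref{tri}(i). For $K\le R$, the difference $\phi\beta u-\mathcal N_{\le R}$ leaves two terms. In each of them, $Q_{\ge R^2/\lambda}$ acts on $\phi$ or on $u$. By \eqref{mod}, Lemma \ref{tri}(iii) applies to these terms. The narrow pairs thus contribute
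$$\lesssim R^{-\frac14}(\lambda/\mu)^{2\eta}+\log(2R)\big(R^{-\frac12}(\lambda/\mu)^\eta+(\mu/\lambda)^{\frac18}\big).$$
Since $R\sim(\lambda/\mu)^{1/n}$ and $\eta=1/(16n)$, this proves \eqref{good}.

\subsection{The second sum in \eqref{tele}}
Fix $R$, and write $\mu=\mu_R$. The function $\mathcal N_R$ is a sum over $K\le R$ and $(I,J)\in\mathcal P_K$ of at most two terms of the form
$$\lambda^{-\frac12}a\,\beta b,\qquad a=\lambda^{\frac12}Q'P_I\phi,\quad b=Q''P_Ju .$$
Each of $Q',Q''$ is $Q_{<R^2/\lambda}$, $Q_{<R^2/(4\lambda)}$, or the difference of these two. If $R\ge2$, then either $K=R$, or one of $Q',Q''$ is the difference.

Put $\gamma=\norm a_{V^2}\norm b_{V^2}$. By \eqref{cells} and the Cauchy--Schwarz inequality, the sum of $\gamma$ over all terms of $\mathcal N_R$ is $\lesssim R^3$.

Let $\omega=\omega_J$. By \eqref{dsize}, the spectra of $a$ and $b$ lie in $\{|\tau-\omega\cdot\xi|\lesssim R^2/\lambda\}$. By \eqref{nullform},
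$$P_{\le\mu}(\lambda^{-\frac12}a\beta b)=Ge_{-\omega}+G'e_\omega,$$
where
$$G=\lambda^{-\frac12}P_{\le\mu}(ab^\omega),\qquad G'=\lambda^{-\frac12}P_{\le\mu}(ab^{-\omega}).$$
Both $G$ and $G'$ belong to $L^1_tL^2_x$, since $a$ decays rapidly in time.

The spectrum of $G'$ lies in $\Gamma_{\omega,2\mu}$. By \eqref{small} and the $L^4$ estimate, $\norm{G'}\lesssim R\lambda^{-1/2}\gamma$. So \eqref{off} gives
$$|(G'e_\omega,v)|\lesssim R\,(\mu/\lambda)^{\frac12}\gamma\norm v_Y ,$$
and we include this term in $F$.

We apply Lemma \ref{crit} to $G/\gamma$. The bound \eqref{c1} follows from H\"older's inequality and \eqref{locstr}, used on both factors with $(q,r)=(2s,2s')$. For \eqref{c2} there are three cases.
\begin{itemize}
\item If $R=1$, then $\mu\sim\lambda$, and the $L^4$ estimate gives $\norm G\lesssim\lambda^{1/2}\gamma$.
\item If $K=R\ge2$, then Corollary \ref{cor}(ii) gives $\norm G\lesssim\mu^{1/2}(\lambda/\mu)^\eta\gamma$.
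\item Otherwise one factor has modulation $\gtrsim R^2/\lambda$. Then Corollary \ref{cor}(i) and \eqref{mod} give $\norm G\lesssim\mu^{1/2}\gamma$.
\end{itemize}
Thus $Ge_{-\omega}$ is a source atom times a constant $\lesssim R^{C'}(\mu_R/\lambda)^{1/28}\gamma$.

Finally, $\mu_R/\lambda=c_1R^{-n}$. Enlarging $n$ if necessary, both
$$R^{3+C'}(\mu_R/\lambda)^{\frac1{28}}\qquad\text{and}\qquad R^4(\mu_R/\lambda)^{\frac12}$$
are summable over $R$. This completes the proof.\qed

\section{Proof of Lemma \ref{K3}}\label{pf3}

Let $\Psi=fe_\omega$ come from an $(\omega,\lambda)$-atom, and let $\norm\phi_Z=1$. Then $\phi\beta\Psi=\phi f\,e_{-\omega}$. We use the inequalities
\begin{equation}\label{nfa}
|(Ge_{-\omega},v)|\le\norm G_{1,2;\omega}\norm v_E,\qquad\norm{\phi f}_{1,2;\omega}\le\norm\phi_{L^4}\norm f_{\frac43,4;\omega}\lesssim\norm\phi_{L^4}.
\end{equation}

\subsection{High frequencies}
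If $\lambda'\ge16\lambda$, then $\phi_{\lambda'}f$ has frequency $\sim\lambda'$. By \eqref{nfa} and \eqref{L4}, these pieces contribute
$$\lesssim\sum_{\lambda'}\sum_{\mu\sim\lambda'}\norm{\phi_{\lambda'}}_{L^4}\norm{v_\mu}_E\lesssim\norm v_X .$$
We include them in $F$, and assume from now on that $\phi$ has frequency $\lesssim\lambda$. Then only $O(1)$ of the terms $P_\mu(\phi f)$ with $\mu>\mu_1$ are nonzero. By \eqref{nfa} we can include these in $F$ as well.

\subsection{Low frequencies}
Let $\mu\le\mu_1$ and $R=R(\mu)$. Write $\phi=\phi'+\phi''+\phi'''$, where
\begin{itemize}
\item $\phi'$ is the part of $\phi$ with $d_\omega(\xi)>R/\lambda$;
\item $\phi''=Q_{\ge R^2/\lambda}(\phi-\phi')$;
\item $\phi'''=Q_{<R^2/\lambda}(\phi-\phi')$.
\end{itemize}

By Lemma \ref{str}, summed over dyadic values of $d_\omega$, we have $\norm{\phi'}_{8,8/3;\omega}\lesssim(\lambda/R)^{1/4}$. By \eqref{atom}, $\norm f_{8/7,8;\omega}\lesssim\lambda^{-1/4}$. Hence
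$$\norm{\phi'f}_{1,2;\omega}\lesssim R^{-\frac14}.$$

By \eqref{dsize}, on the Fourier support of $\phi-\phi'$ we have $\an\xi\gtrsim\lambda/R$ and $|\omega_h(\xi)-\omega|\lesssim R/\lambda$. So \eqref{mod} gives
$$\norm{\phi''}\lesssim(\lambda/R)^{-\frac12}(\lambda/R^2)^{\frac12}=R^{-\frac12}.$$
Since $\norm f_{2,\infty;\omega}\lesssim1$, it follows that $\norm{\phi''f}_{1,2;\omega}\lesssim R^{-1/2}$.

The numbers $R(\mu)^{-1/4}$ are summable over $\mu\le\mu_1$. By \eqref{nfa}, all the terms $P_\mu((\phi'+\phi'')f)e_{-\omega}$ can therefore be included in $F$.

It remains to consider $G=P_\mu(\phi'''f)$. It belongs to $L^1_tL^2_x$, and its spectrum lies in $\{|\tau-\omega\cdot\xi|\lesssim R^2/\lambda\}$. The bound \eqref{c1} follows from \eqref{locstr} for $\phi'''$ and \eqref{fbound} for $f$, both with $(q,r)=(2s,2s')$. On the spectrum of $G$, the variable dual to $y=t-\omega\cdot x$ is $O(\mu)$. So Bernstein's inequality in $y$ and \eqref{nfa} give
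$$\norm G\lesssim\mu^{\frac12}\norm{\phi'''f}_{1,2;\omega}\lesssim\mu^{\frac12},$$
which implies \eqref{c2}. By Lemma \ref{crit}, $\norm{Ge_{-\omega}}_{\mathcal A}\lesssim(\mu/\lambda)^{1/56}$. We take $A$ to be the sum of these terms over $\mu\le\mu_1$.\qed

\section{Proof of Lemmas \ref{str} and \ref{bil}}\label{pffree}

\subsection{Proof of Lemma \ref{str}}
If $p\le\min(q,r)$ and the $F_k$ have disjoint supports, then
$$\Big\Vert\sum F_k\Big\Vert_{q,r;\omega'}^p\le\sum\norm{F_k}_{q,r;\omega'}^p .$$
So it suffices to consider a free wave $u=S_h(t)g$, and by conjugation we may take $h=\an\cdot_\kappa$. The case $\omega'=0$ and the $L^4$ estimate are the classical Strichartz estimates for the Klein--Gordon equation \cite{Str,KT}.

By rotation it remains to treat $\omega'=(1,0)$. We use the variables $\zeta=h(\xi)-\xi_1$ and $\nu=\xi_2$. In these,
$$h=\frac\zeta2+\frac{\nu^2+\kappa^2}{2\zeta},\qquad\frac{d\xi}h=\frac{d\zeta\,d\nu}\zeta .$$
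On the plane $t=y+x_1$, the wave $h(D)^{-1/2}u$ is a constant multiple of
$$\iint e^{i(x_2\nu-x_1\zeta-yh)}\,\zeta^{-1}h^{\frac12}\,\widehat g\;d\zeta\,d\nu .$$
This is a unitary evolution in $y$, applied to a function of norm $\sim d^{-1/2}\norm g$.

Consider the kernel of this evolution, smoothly localized to $\zeta\sim d$. The integral in $\nu$ is Gaussian, and gives a constant times $(\zeta/|y|)^{1/2}e^{i\zeta x_2^2/(2y)}$. The remaining phase has second derivative of size $\kappa^2|y|\zeta^{-3}$ in $\zeta$. By van der Corput's lemma, the kernel is $O(d^2/|y|)$.

The non-endpoint Strichartz theorem \cite{KT} now bounds the $L^q_yL^r_x$ norm by a multiple of $d^{2/q-1/2}\norm g$. Since $\frac2q-\frac12=\frac1q-\frac1r$, the lemma follows.\qed

\subsection{Proof of Lemma \ref{bil}}
First let $u_1$ and $u_2$ be free waves. By almost orthogonality we may restrict both frequencies to squares of side $O(\mu)$. For fixed $(\tau,\xi)$, the admissible $\xi_1$ then form a convex set of diameter $O(\mu)$. On this set the function $h_1(\xi_1)+h_2(\xi-\xi_1)$ is monotone in the direction $\mathbf e$, with derivative at least $\vartheta$ in modulus. Therefore
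$$\int\delta\big(\tau-h_1(\xi_1)-h_2(\xi-\xi_1)\big)\,d\xi_1\lesssim\mu/\vartheta .$$
By the Cauchy--Schwarz inequality, the estimate holds for free waves with the constant $B_2=(\mu/\vartheta)^{1/2}$. It extends to $U^2\times U^2$ by summing over pairs of intervals. By Lemma \ref{str}, it holds on $U^4\times U^4$ with the constant $B_4=(\lambda_1\lambda_2)^{1/2}$.

Now take a $U^p$-atom, and group its steps according to their size $2^{-j}$, $j\ge0$. This writes it as $\sum_ja_j$, where $a_j$ has $O(2^{jp})$ steps. Thus $\norm{a_j}_{U^s}\lesssim2^{j(p/s-1)}$ for $s=2,4$. For two such atoms, the geometric mean of the two estimates gives
$$\norm{P_{\le\mu}(a_ja'_k)}\lesssim B_2^{1-\eta}B_4^\eta\;2^{(j+k)\left[(1-\eta)(\frac p2-1)-\eta(1-\frac p4)\right]} .$$
The bracket is negative if $p$ is close enough to $2$. Summing over $j$ and $k$ proves the lemma.\qed

\end{document}
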